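# Complete G₂ manifolds with cohomogeneity two T²×SU(2) symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study complete G₂ manifolds with a cohomogeneity two action of $T^2\times SU(2)$ such that the three-form does not vanish on the $SU(2)$-orbits. We reduce the torsion-free condition to a Dirichlet problem for a $2\times2$ matrix on a half-plane, and we solve it without a small parameter. Each convex lattice chain, together with an admissible semidefinite matrix $Q_\infty$, determines a unique complete metric with holonomy G₂ and volume growth of order $7-\operatorname{rank}Q_\infty$. This classifies the manifolds with these asymptotics, including all equivariantly asymptotically conical ones.

## 1. Introduction

The first complete metrics with holonomy G₂ were found by Bryant and Salamon [BS]. The later non-compact examples come mainly from two methods. The first imposes a cohomogeneity one symmetry and studies ODEs. In this way Foscolo, Haskins and Nordström [FHN2] classified the complete examples with $SU(2)^2\times U(1)$ symmetry. The second is perturbative. It gives asymptotically locally conical (ALC) metrics on circle bundles over Calabi–Yau manifolds [FHN1] and orbifolds [Fo], provided that the circles are short enough. A moduli and rigidity theory for ALC spaces is developed in [FHN3].

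Aslan and Trinca [AT] began the study of the next case, a cohomogeneity two action of $T^2\times SU(2)$. Using the multi-moment maps of Madsen and Swann [MS1, MS2], they determined the orbit types, described the structure locally and studied invariant calibrated submanifolds. This leaves the global question: which complete G₂ manifolds have this symmetry? Here the torsion-free condition is a non-linear PDE with no small parameter.

In dimension four the model is the Gibbons–Hawking ansatz [GH, Bi]. A complete hyperkähler metric of finite type with a triholomorphic circle action is determined by its centres and by the value of a harmonic function at infinity. We prove a G₂ analogue.

### 1.1. Main results

The restriction of $\varphi$ to an $SU(2)$-orbit is a constant multiple $c$ of the invariant volume form. We assume $c\neq0$. Replacing $\varphi$ by $-\varphi$ if necessary, we take $c>0$.

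The role of the centres is played by an *integral ladder* $\theta$ with $N\ge1$ corners (Definition 2.1). It amounts to the number $c$ and a convex lattice chain $v_0,\dots,v_N$. The role of the harmonic function is played by $Q=H/\det H$, where $H$ is the Gram matrix of the two generators of $T^2$. We call a symmetric matrix $Q_\infty\ge0$ *admissible* if its image is not the line spanned by $v_0$ or by $v_N$. A manifold has *type* $Q_\infty$ if its multi-moment map is proper and $Q$ tends to $Q_\infty$ at the natural rate (Definition 2.2).

**Theorem** (Theorem 6.4). *For every integral ladder $\theta$ and every admissible $Q_\infty$, there is a complete simply connected manifold $M(\theta,Q_\infty)$ with holonomy G₂ and a cohomogeneity two action of $T^2\times SU(2)$, with ladder $\theta$ and type $Q_\infty$. It has $b_2=N-1$ and $b_3=1$, and its volume growth has order $7-\operatorname{rank}Q_\infty$.*

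**Theorem** (Theorem 7.3 and Corollary 7.4). *Let $M$ be a complete simply connected G₂ manifold with such an action, with $c>0$ and of type $Q_\infty$. Then $M$ has an integral ladder $\theta$. If $Q_\infty$ is admissible, then $M\cong M(\theta,Q_\infty)$. Every equivariantly asymptotically conical example has type $0$.*

Rank one gives the volume growth of ALC spaces, with no restriction on the length of the bounded direction of $T^2$. In rank two the $T^2$-orbits stay bounded and the volume growth is quintic. Already on $S^3\times\mathbb R^4$ we obtain a three-parameter family of metrics, up to scale.

We do not treat $c=0$ or the two excluded rays of matrices. Nor do we prove that every complete example has one of our asymptotic types.

### 1.2. Overview of the paper

Section 2 fixes notation, and Section 3 reduces the torsion-free condition to one matrix equation. In Section 4 we freeze a scalar coefficient of this equation and prove comparison and concavity results. These use Hamilton's null-vector argument [Ha] and a three-point function in the manner of Korevaar [Ko].

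The coefficient involves a determinant and destroys the comparison principle. In Section 5 we recover it by sliding [BN] from above and below simultaneously: contact in one direction, together with the opposite bound, controls the determinant. Section 6 extends the metrics over the singular orbits, Section 7 proves the classification, and Section 8 gives examples. Reduction to a half-plane has a well-known counterpart for toric gravitational instantons; see [LS].

## 2. Preliminaries

### 2.1. Conventions

Symmetric matrices are ordered as quadratic forms. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Put
$$J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad u\wedge v=u^TJv,\qquad \operatorname{cof}A=JAJ^T .$$
Let $e^1,e^2,e^3$ be left-invariant forms on $SU(2)$ with $de^1=e^{23}$ and cyclically. Let $E_i$ be the dual basis, so that $\exp(2\pi E_1)=-1$. We write $e=(e^1,e^2)^T$.

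Relative to an associative plane with orthonormal coframe $\eta^a$, a G₂-structure has the form
$$\varphi=\eta^{123}-\sum\eta^a\wedge\omega_a,\qquad *\varphi=\mathrm{vol}_4-\sum_{\rm cyclic}\eta^{bc}\wedge\omega_a, \tag{2.1}$$
where $(\omega_a)$ is a standard hyperkähler triple on the orthogonal complement.

### 2.2. The action

Let $M$ be a simply connected G₂ manifold with a cohomogeneity two action of $T^2\times SU(2)$ and $c>0$. Write the effective group as $\mathcal G=(\mathbb R^2\times SU(2))/\Gamma$, with generators $U_1,U_2,V_1,V_2,V_3$. The multi-moment maps are $\nu:M\to\mathbb R$ and the equivariant maps $\mu,\zeta^1,\zeta^2:M\to\mathbb R^3$, given by
$$d\nu=\varphi(U_1,U_2,\cdot),\quad \mu_k=-{*\varphi}(U_1,U_2,V_i,V_j),\quad \zeta^l_k=-\varphi(U_l,V_i,V_j)$$
for $(i,j,k)$ cyclic. Put $m=|\mu|$, $s=m^2$ and $G=(\zeta^l\cdot\zeta^k)$.

We use the following facts from [AT, §§4 and 6]. The strata on which $SU(2)$ has fixed points are absent, because $c\ne0$.

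* The quotient $M/\mathcal G$ is a surface with corners, and the action is free over its interior.
* Over an edge, which we call a *rod*, the stabilizer is a circle not contained in $T^2$. It rotates a normal plane faithfully.
* Over a corner the stabilizer is a two-torus acting faithfully and diagonally on $\mathbb C^2$. It is connected because the nearby principal orbits are free.
* The map $\mu$ is non-zero over the interior and zero over the corners. It is constant along $\nabla\nu=U_1\times U_2$, which is tangent to the rods.
* The map $(m,\nu)$ is a local diffeomorphism on the interior.

### 2.3. Ladders and asymptotic types

**Definition 2.1.** A *ladder* is a continuous piecewise affine map $\theta:\mathbb R\to\mathbb R^2$, with corners $\nu_1<\dots<\nu_N$ ($N\geq 1$) and slopes $v_0,\dots,v_N$, such that
$$\theta\wedge\theta'=c>0,\qquad v_j-v_{j-1}=q_j\ell_j,\quad\text{where } \ell_j=\theta(\nu_j)\text{ and }q_j>0 .$$
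It is *integral* if the elements $(2\pi Jv_j,-1)$ generate a discrete subgroup $\Gamma\subset\mathbb R^2\times\{\pm1\}$, and each $(2\pi J(v_j-v_{j-1}),1)$ is primitive in $\Gamma\cap(\mathbb R^2\times\{1\})$.

The function $\theta\wedge v_0$ equals $c$ on the first ray and is convex while it is positive. So it is positive everywhere, and its final slope $v_N\wedge v_0$ is positive. Hence $v_0,v_N$ are independent, $|\theta|\approx1+|\nu|$, and there is a basis in which $\theta_1>0$ everywhere.

According as $Q_\infty$ has rank $0$, $1$ or $2$, let $(\lambda,\gamma)$ be $(\frac83,\frac23)$, $(3,1)$ or $(2,1)$. Put
$$\rho=\big(s+(1+\nu^2)^{\lambda/2}\big)^{1/\lambda},\quad f=s\rho^{-\gamma},\quad a_0=s\rho^{\gamma},\quad r_j=\big((\nu-\nu_j)^2+s\big)^{1/2},\quad L_j=\ell_j\ell_j^T .$$

**Definition 2.2.** $M$ has *type* $Q_\infty$ if $(m,\nu)$ is proper and, outside a compact set,
$$Q\gtrsim\rho^{-\gamma}I,\qquad |Q-Q_\infty|\lesssim\rho^{-\gamma}.$$

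Our model solution is $G_0=\theta\theta^T+sQ_\infty+fI$. For admissible $Q_\infty$ and $\tau\ge1$, with $\nu$ fixed,
$$s\det G_0\approx a_0^2,\quad G_0(\tau s)\le\tau G_0(s),\quad f(\tau s)\ge\tau^{1/2}f(s),\quad a_0(\tau s)\le\tau^{3/2}a_0(s). \tag{2.2}$$
The first relation follows from
$$\det(\theta\theta^T+sR)=s\,\theta^T(\operatorname{cof}R)\theta+s^2\det R. \tag{2.3}$$
In rank one it uses admissibility, which gives $\theta^T(\operatorname{cof}Q_\infty)\theta\approx\nu^2$ for large $|\nu|$.

## 3. Local characterization

In this section we show that the torsion-free condition is the equation
$$G_{\nu\nu}-\tfrac12(G_\nu-cJ)G^{-1}(G_\nu+cJ)+a\,G_{ss}=0,\qquad a=4\sqrt{s\det G}. \tag{E}$$

Let $G>0$ be smooth on $\{s>0\}$, with $Q:=G_s>0$. Choose $Z$ with $ZZ^T=G$ and $\det Z>0$. On $\{s>0\}\times\mathbb R^2_t\times SU(2)$ put
$$\alpha=Ze,\quad \alpha'=\tfrac12(G_\nu-cJ)G^{-1}\alpha,\quad \vartheta=dt-J\alpha',\quad \sigma=d\alpha-d\nu\wedge\alpha',$$
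and, with $\sigma_0=d(me^3)$,
$$\varphi=\vartheta^1\wedge\vartheta^2\wedge d\nu-\vartheta^T\wedge\sigma-\det Q\;d\nu\wedge\sigma_0 . \tag{3.1}$$
A different choice of $Z$ amounts to a right translation by $\exp(\chi(s,\nu)E_3)$.

**Proposition 3.1.** *If $G$ solves (E), then (3.1) is a torsion-free G₂-structure. Its invariants $c,\nu,m,G,Q$ are the given ones. The metric on the orbit space is $\det Q\,(d\nu^2+a^{-1}ds^2)$, and the volume form is a constant multiple of $\det Q\,ds\,d\nu$ times Haar measure.*

*Proof.* By solving a linear ODE in $\nu$ we can choose $Z$ with $2Z_\nu Z^T=G_\nu-cJ$. Then $\alpha'=Z_\nu e$ and
$$\sigma=d'\alpha=dm\wedge Z_me+ZJe\wedge e^3,$$
where $d'$ is the differential at fixed $\nu$. It follows that
$$\sigma_0^2=ds\wedge e^{123},\qquad\sigma_l\wedge\sigma_0=0,\qquad\sigma_l\wedge\sigma_k=Q_{lk}\sigma_0^2 .$$
Put $H=Q/\det Q$. Then $\varphi$ has the form (2.1), with
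$$\eta=(H^{1/2}\vartheta,\sqrt{\det Q}\,d\nu),\qquad\omega=(H^{-1/2}\sigma,\sqrt{\det Q}\,\sigma_0).$$
The triple has the standard orientation exactly when $\det Z>0$, as one sees from $Z=mI$. Thus
$$*\varphi=\tfrac12\det Q\,\sigma_0^2-\vartheta^1\wedge\vartheta^2\wedge\sigma_0-d\nu\wedge\vartheta^T\wedge QJ\sigma .$$
We sort $d\varphi$ and $d{*\varphi}$ by their degree in $\vartheta$ and $d\nu$. They vanish if and only if $d'\sigma=0$ and
$$d'\vartheta=-J\sigma_\nu,\quad \sigma_\nu^T\wedge J\sigma=0,\quad J\vartheta_\nu\wedge\sigma_0+d'Q\wedge J\sigma=0,\quad \vartheta_\nu^T\wedge\sigma=d'(\det Q)\wedge\sigma_0. \tag{3.2}$$
The remaining components are the $\nu$-derivatives of the algebraic relations above.

The first equation holds by construction. The second says that the skew part of $Z_\nu Z^T$ is independent of $m$. The third reads
$$Z_{\nu\nu}+Q_m\operatorname{cof}Z=0. \tag{3.3}$$
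Multiplying by $2Z^T$ and using $Q_m=2mG_{ss}$ turns (3.3) into (E). The fourth says that $Z_{\nu\nu}Z^T$ is symmetric and that $\langle\operatorname{cof}Z_{\nu\nu},Z_m\rangle+m(\det Q)_m=0$. Both follow from (3.3).

Finally, $\mathrm{vol}_4=m\det Q\,dm\wedge e^{123}$. Restricting the triple to $\ker dm$ shows that the induced volume form there is $(m\det Z\det Q)^{1/2}e^{123}$. Hence $|dm|^2=\det Z/(m\det Q)$, which gives the metric on the orbit space. The invariants are read off from (3.1). ∎

## 4. The equation with a prescribed coefficient

In this section $a>0$ is a given function. All matrix functions are symmetric, continuous, and $C^2$ on each closed strip between the lines $\nu=\nu_j$. A kink along such a line is *convex* or *concave* according to the sign of the jump of $\partial_\nu$. Thus $\theta\theta^T$ has convex kinks, with jumps $2q_jL_j$.

For a unit vector $\xi$ and $\beta\in\mathbb R^2$, put
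$$\mathcal L_a^\beta\Phi=(\Phi_{\nu\nu}+a\Phi_{ss})(\xi,\xi)-2\Phi_\nu(\beta,\xi)+2\Phi(\beta,\beta),\qquad \mathcal E^\beta_a(G)=\mathcal L^\beta_aG-2c\,\beta^TJ\xi .$$
If $G>0$, then $\min_\beta\mathcal E^\beta_a(G)$ is the left side of (E) evaluated on $\xi$. Moreover,
$$\mathcal E_a^\beta(\theta\theta^T+K)=\mathcal L_a^\beta K+2(\theta'\cdot\xi-\theta\cdot\beta)^2. \tag{4.1}$$

A *subsolution* has convex kinks and satisfies $\mathcal E_a^\beta\ge0$ for all $\xi,\beta$. A *supersolution* has concave kinks and, for each $\xi$, satisfies $\mathcal E^\beta_a\le0$ for some $\beta$. Since $\mathcal E^\beta_a$ is affine, convex combinations of subsolutions are subsolutions.

### 4.1. Comparison and concavity

**Lemma 4.1.** (i) *If $\Phi\ge0$ has concave kinks and $\Phi\xi=0$ at an interior point, then $\mathcal L^\beta_a\Phi\ge0$ there, for every $\beta$.*

(ii) *On a compact domain in $\{s>0\}$, let $\underline G$ be a subsolution and let $\overline G>\theta\theta^T$ be a supersolution. If $\underline G\le\overline G$ on the boundary, then $\underline G\le\overline G$ everywhere. The differential inequalities are needed only where the conclusion fails.*

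*Proof.* (i) Clearly $\Phi_{ss}(\xi,\xi)\ge0$. The function $h\mapsto\Phi(s,\nu+h)(\xi-\frac h2\beta,\xi-\frac h2\beta)$ has a minimum at $0$ and no convex kink. So its one-sided second derivatives
$$\Phi_{\nu\nu}(\xi,\xi)-2\Phi_\nu(\beta,\xi)+\tfrac12\Phi(\beta,\beta)$$
are non-negative.

(ii) For small $\delta>0$ we have $K_\delta=\overline G-\theta\theta^T-\delta s^2I>0$. With the supersolution's $\beta$, formula (4.1) gives $\mathcal L^\beta_aK_\delta<0$, and also $\mathcal L^\beta_a(\overline G-\underline G)\le0$. If the conclusion fails, the least $\epsilon>0$ with $\overline G-\underline G+\epsilon K_\delta\ge0$ contradicts (i). ∎

**Lemma 4.2.** *Let $\mathcal R\subset\{s>0\}$ be a closed coordinate rectangle, and let $a>0$ be Hölder continuous. Let $G^\partial>\theta\theta^T$ be smooth and affine in $s$, with $\mathcal E_0^\beta(G^\partial)\ge0$ for all $\xi,\beta$. Then there is a unique solution $G>\theta\theta^T$ equal to $G^\partial$ on $\partial\mathcal R$. It is concave in $s$ and satisfies $G\ge G^\partial$. Its Lipschitz norm is bounded in terms of $G^\partial$, $\mathcal R$ and $\inf a$.*

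*Proof.* We work in $W^{2,p}$ with $p$ large, so solutions are $C^1$ on $\mathcal R$ and $C^2$ inside. Uniqueness and the inequality $G\ge G^\partial$ follow from Lemma 4.1.

*Concavity.* For $s_1\le s_2\le s_3$ put
$$\Phi=(s_3-s_1)G(s_2,\nu)-(s_3-s_2)G(s_1,\nu)-(s_2-s_1)G(s_3,\nu).$$
Suppose that $\Phi\ge0$ fails. Take the least $\epsilon>0$ with $\Phi+\epsilon K_\delta(s_2,\nu)\ge0$, where $K_\delta=G-\theta\theta^T-\delta s^2I$, and take a null vector $\xi$. At the contact point we have $s_1<s_2<s_3$ and $\nu$ is interior, since otherwise $\Phi=0$.

Let $\beta$ be the minimizer at $(s_2,\nu)$, and put $I_i=\mathcal E_0^\beta(G)(s_i,\nu)$. We claim that $I_1,I_3\ge0$. If $s_i$ is an endpoint, this is the hypothesis on $G^\partial$. Otherwise, minimality in $s_i$ gives $G_{ss}(s_i)(\xi,\xi)\le0$, and the equation gives $I_i\ge0$.

The three weights in $\Phi$ sum to zero, so the terms in $c$ cancel. In the variables $(s_2,\nu)$ we therefore get
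$$\mathcal L^\beta_a\Phi=-(s_3-s_2)I_1-(s_2-s_1)I_3\le0 .$$
Since $\mathcal L_a^\beta K_\delta<0$, this contradicts Lemma 4.1(i).

*Estimates.* Let $s_\pm$ be the endpoints in $s$. Since $G_{\nu\nu}+aG_{ss}\ge0$, the scalar maximum principle gives
$$G^\partial\le G\le G^\partial+C(s-s_-)(s_+-s)I .$$
With concavity, this bounds $G_s$. The equation and concavity show that $G$ is convex in $\nu$. As $G\ge G^\partial$ with equality at both ends, this bounds $G_\nu$. The non-linear term is now bounded, and odd reflection of $G-G^\partial$ gives a $W^{2,p}$ bound.

*Existence.* Apply the continuity method to the data $(\kappa G^\partial+(1-\kappa)I,\ \kappa c,\ \sqrt\kappa\,\theta)$ for $\kappa\in[0,1]$, starting from $G=I$. The estimates give closedness. The linearization is $\mathcal L^\beta_a$ at the minimizing $\beta$. It has index zero, and it is injective by the proof of Lemma 4.1(ii). This gives openness. ∎

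### 4.2. Barriers

Fix an admissible $Q_\infty$, and put
$$\overline K=fI+\sum_j\Big(\frac{s}{1+r_j}I+q_jk_jL_j\Big),\qquad k_j=r_j-|\nu-\nu_j|\approx s/r_j .$$

**Lemma 4.3.** *There is $\Lambda$ such that $\theta\theta^T+sQ'+\overline K$ is a strict supersolution whenever $a\ge\Lambda a_0$ and $0\le Q'\le Q_\infty$. Moreover, $\theta\theta^T+sQ_\infty+\overline K\approx G_0$.*

*Proof.* The kinks cancel. Direct differentiation gives
$$-f_{ss}\approx\rho^{-\gamma-\lambda},\qquad -\Big(\frac s{1+r_j}\Big)_{ss}\ge\frac1{4r_j(1+r_j)^2},\qquad -(k_j)_{ss}=\frac1{4r_j^3},$$
as well as $(k_j)_{\nu\nu}=s/r_j^3$ and $|(k_j)_\nu|\le s/r_j^2$. Hence
$$-a\overline K_{ss}(\xi,\xi)\gtrsim\Lambda\Big(s\rho^{-\lambda}+\sum_{r_j\le1}\Big(\frac s{r_j}+\frac{s}{r_j^3}(\ell_j\cdot\xi)^2\Big)\Big). \tag{4.2}$$
It suffices to choose $\beta$ so that the other terms in (4.1) are bounded above by a constant times the bracket.

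Where $s\ge(1+\nu^2)^{\lambda/2}$, take $\beta=0$. The other terms are then $O(1)$, while $s\rho^{-\lambda}\approx1$.

Elsewhere $\rho\approx1+|\nu|$. Take $\beta$ with
$$\theta\cdot\beta=\theta'\cdot\xi,\qquad|\beta|\lesssim1/\rho,\qquad Q_\infty(\beta,\beta)\lesssim\rho^{-\lambda}. \tag{4.3}$$
A multiple of $\theta$ works, except in rank one for large $|\nu|$. There admissibility lets us take $\beta\in\ker Q_\infty$. Now $sQ'$ and $fI$ contribute $O(s\rho^{-\lambda})$, and an index with $r_j\ge1$ contributes $O(s\rho^{-3})$. An index with $r_j\le1$ contributes at most a constant times
$$sr_j^{-3}(\ell_j\cdot\xi)^2+sr_j^{-2}|\ell_j\cdot\xi|+sr_j^{-1}.$$
All these terms are dominated by (4.2) when $\Lambda$ is large.

For the last assertion, $s/(1+r_j)\lesssim f$. Also $k_jL_j\lesssim\theta\theta^T+sI$ where $r_j\le1$. ∎

In rank two we put $\underline K=0$. In the other cases $\gamma=\lambda-2$, and we use the following lemma.

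**Lemma 4.4.** *Let $\operatorname{rank}Q_\infty\le1$. There are $\Lambda$ and $\underline K\approx fI$, with $|\underline K_\nu|\lesssim f/\rho$ and $|\underline K_s|\lesssim f/s$, such that $\theta\theta^T+\underline K$ has convex kinks and*
$$\mathcal E_a^\beta(\theta\theta^T+sQ'+\underline K)\gtrsim f\,(\rho^{-2}+|\beta|^2)\qquad\text{for all }\beta,\ \ Q'\ge0,\ \ 0\le a\le a_0/\Lambda. \tag{4.4}$$

*Proof.* Choose a smooth function $U$ with $U''>0$, equal to $x+x^{1-\lambda}$ for $x\gg0$ and to $|x|^{1-\lambda/2}$ for $x\ll0$. Then $U>\max(x,0)$ and $UU''\approx(1+|x|)^{-\lambda}$. With $T=s^{1/\lambda}$ and $x=\nu/T$, put
$$G^0=T^2\big(U(x)^2v_Nv_N^T+U(-x)^2v_0v_0^T\big).$$
If $c$ is replaced by $0$, then
$$\min_\beta\mathcal E_0^\beta(G^0)=2(UU'')(x)(v_N\cdot\xi)^2+2(UU'')(-x)(v_0\cdot\xi)^2\approx(1+|x|)^{-\lambda}.$$

Let $\theta^0$ equal $\nu v_N$ for $\nu\ge0$ and $\nu v_0$ for $\nu\le0$. Let $\chi(x)$ vanish for $|x|\le1$ and equal $1$ for $|x|\ge2$. Put
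$$\hat G=G^0+\chi(x)(\theta\theta^T-\theta^0\theta^{0T}),\qquad\hat K=\hat G-\theta\theta^T .$$
We claim that, for $s\ge s_0$ large, $\hat G$ is smooth, $\hat K\approx fI$, and $\mathcal E_0^\beta(\hat G)\gtrsim f(\rho^{-2}+|\beta|^2)$.

On a bounded range of $x$, divide by $T^2$ and use $x$ as the variable. Both $c$ and the correction term become $O(1/T)$, so the claim follows from the formula for $G^0$.

For large $|x|$ we have $\hat K=G^0-\theta^0\theta^{0T}\approx fI$, with first and second $\nu$-derivatives $O(f/|\nu|)$ and $O(f/\nu^2)$. By (4.1) the claim then holds with $\theta^0$ in place of $\theta$. Now $\theta-\theta^0$ is constant on each outer ray. So for each $\beta$ there is $\beta'=\beta+O(|\beta|/|\nu|)$ with $\theta^0\cdot\beta'=\theta\cdot\beta$. Replacing $\beta'$ by $\beta$ changes $\mathcal L_0^\beta\hat K$ by $O(|\nu|^{-1})f(\rho^{-2}+|\beta|^2)$, which is absorbed. This proves the claim.

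Finally, put $\underline K(s)=\frac{s}{s+s_0}\hat K(s+s_0)$. Then $\theta\theta^T+\underline K$ is a convex combination of $\theta\theta^T$ and $\hat G(s+s_0)$, so (4.4) holds for $a=0$ and $Q'=0$. The explicit formulas give the stated derivative bounds, and also $|\underline K_{ss}|\lesssim\rho^{-\gamma-\lambda}$. Hence $a_0|\underline K_{ss}|\lesssim f\rho^{-2}$. The term $sQ'$ only increases $\mathcal E_a^\beta$. ∎

## 5. Existence of solutions

We now restore the dependence of $a$ on $G$. Integrality plays no role in this section.

**Theorem 5.1.** *For every ladder and every admissible $Q_\infty$, equation (E) has a smooth solution $G=\theta\theta^T+sQ_\infty+K$ on $\{s>0\}$. It is concave in $s$, and it satisfies $G\approx G_0$ and*
$$\underline K\lesssim K\lesssim fI+\sum_j\frac s{r_j}L_j,\qquad \rho^{-\gamma}I\lesssim Q,\qquad 0\le Q-Q_\infty\le K/s. \tag{5.1}$$

*Proof.* Put $\underline G=\theta\theta^T+sQ_\infty+\underline K$ and $\overline G=\theta\theta^T+sQ_\infty+\overline K$. Both are comparable to $G_0$.

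*Step 1: a truncated problem.* Let $\mathcal R=[1/S,S]\times[-S,S]$. Mollify $\underline G(1/S,\cdot)$ and $\underline G(S,\cdot)$ in $\nu$, using an even kernel at a very small scale. Interpolate affinely in $s$, and call the result $G^\partial$.

Mollification preserves the inequality $\mathcal E_0^\beta\ge0$. It increases $\underline G$, which is convex in $\nu$. So Lemma 4.2 applies, and $G^\partial\ge\theta\theta^T+sQ_\infty$. Since $\rho\approx S$ on the sides $\nu=\pm S$, we have, uniformly in $S$,
$$\underline K\lesssim G^\partial-\theta\theta^T-sQ_\infty\lesssim fI\quad\text{on }\partial\mathcal R. \tag{5.2}$$

For $\Lambda_1\ge1$, let $a[G]$ be the median of $a_0/\Lambda_1$, $4\sqrt{s\det G}$ and $\Lambda_1a_0$. Send $G$ to the solution given by Lemma 4.2 with coefficient $a[G]$. This is a continuous self-map of a convex set of uniformly Lipschitz functions, which is compact in $C^{0,1/2}$. Schauder's theorem gives a solution $G$ with $a=a[G]$.

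*Step 2: two-sided sliding.* Fix a large $\tau_0$, independent of $S$ and $\Lambda_1$. Let $\tau\ge\tau_0$ be the least number such that
$$\underline G(s/\tau)\le G(s)\le\overline G(\tau s)\quad\text{on }\mathcal R .$$
It exists because $G>\theta\theta^T$. Suppose that $\tau>\tau_0$. Then one of the two inequalities has a contact point, and by (5.2) and (2.2) this point is interior. Note that $\overline G(\tau s)\lesssim\tau^2\underline G(s/\tau)$.

At an upper contact point, one eigenvalue of $\overline G(\tau s)^{-1}G$ equals $1$, and the other is $\gtrsim\tau^{-2}$. Hence, by (2.2),
$$\sqrt{s\det G}\gtrsim\tau^{-1}\sqrt{s\det G_0(\tau s)}\approx\tau^{-3/2}a_0(\tau s).$$
The function $a_0(s)$ has the same lower bound, and so does $a$. For $\tau_0$ large we get $\tau^2a\ge\Lambda a_0(\tau s)$. So $\overline G(\tau s)$ is a strict supersolution at this point, contradicting Lemma 4.1(i).

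At a lower contact point, the same argument gives $a\lesssim\tau^{3/2}a_0(s/\tau)$. So $\tau^{-2}a\le a_0(s/\tau)/\Lambda$, and $\underline G(s/\tau)$ is a strict subsolution there. This is again a contradiction. In rank two there is no lower contact at all, because $G\ge\theta\theta^T+sQ_\infty$.

Thus $\tau=\tau_0$. Consequently $G\approx G_0$ and $\sqrt{s\det G}\approx a_0$, uniformly in $S$ and $\Lambda_1$. For large $\Lambda_1$ the truncation is inactive, and $G$ solves (E).

*Step 3: the limit.* Now $a\approx a_0$. For a large fixed $\tau$, Lemmas 4.1, 4.3 and 4.4 together with (5.2) give
$$\underline K(s/\tau)\le G-\theta\theta^T-sQ_\infty\le\overline K(\tau s).$$
Concavity in $s$ and convexity in $\nu$ give local Lipschitz bounds. By interior estimates, a subsequence converges smoothly as $S\to\infty$. The limit satisfies the bounds on $K$.

Since $K\ge0$ is concave on $(0,\infty)$, we have $0\le K_s\le K/s$. This proves (5.1) in rank two. In rank at most one, $K\approx fI$ wherever all $r_j\ge1$. There, for large $\tau$,
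$$K_s\ge\frac{K(\tau s)-K(s)}{(\tau-1)s}\gtrsim\rho^{-\gamma}I .$$
This bound extends to the remaining region because $K_s$ decreases in $s$. ∎

## 6. Extension to the singular orbits

Let $\theta$ be integral, let $\mathcal G=(\mathbb R^2\times SU(2))/\Gamma$, and let $G$ be given by Theorem 5.1. The vector $(Jv_j,E_1)$ generates a circle $C_j\subset\mathcal G$ of period exactly $2\pi$. By primitivity, $C_{j-1}\times C_j$ embeds in $\mathcal G$.

We obtain a manifold $M$ from $\mathcal G\times\{s\ge0\}$ by collapsing the cosets of $C_j$ over the $j$-th rod, and those of $C_{j-1}\times C_j$ over the $j$-th corner. Its local models are $(\mathcal G\times_{C_j}\mathbb R^2)\times\mathbb R$, with $m$ the radius in $\mathbb R^2$, and $\mathcal G\times_{C_{j-1}\times C_j}\mathbb C^2$. We show that $\varphi$ extends to $M$.

### 6.1. The rods

**Lemma 6.1.** *Let $G$ be concave in $s$ and solve (E) with $a=\kappa\sqrt{s\det G}$ on a coordinate box of unit size in $\{0<s<C\}$. Let $\theta$ be affine with $\theta\wedge\theta'=c$, and put $R=(G-\theta\theta^T)/s$. Suppose that*
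$$|R|\lesssim1,\qquad 1+|\theta'|\lesssim|\theta|,\qquad\det G\gtrsim s|\theta|^2,\qquad\kappa|\theta|\approx1 .$$
*Then all derivatives of $R$ are uniformly bounded on smaller boxes. This holds up to $s=0$ if the box abuts that line.*

*Proof.* Concavity gives $\mathcal E_0^\beta(G)\ge0$ for every $\beta$. Taking $\beta=\theta\,(\theta'\cdot\xi)/|\theta|^2$ in (4.1), we get $R_{\nu\nu}\ge-C(1+|R_\nu|)I$. So $|R_\nu|\lesssim h^{-1}+h(1+\sup|R_\nu|)$ on intervals of length $h$. The usual absorption argument bounds $R_\nu$.

Write $s=|X|^2$ with $X\in\mathbb R^4$, and put $D=\det G/s$. Then (E) becomes
$$R_{\nu\nu}+\tfrac{\kappa\sqrt D}4\Delta_XR=\frac{(R_\nu J\theta)(R_\nu J\theta)^T+sR_\nu(\operatorname{cof}R)R_\nu+2(W+W^T)-4\det R\;\theta'\theta'^T}{2D},$$
where $W=\theta'\theta^T(\operatorname{cof}R)R_\nu$. The operator is uniformly elliptic and the right side is bounded. By Lemma A.1, $R$ is Hölder continuous. By (2.3), so is the coefficient, and $R$ is a $W^{2,p}$ solution across $X=0$. Schauder estimates bound all derivatives. Finally, smooth radial functions of $X$ are smooth functions of $s$. ∎

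Work in a basis with $\theta_1>0$, and take
$$Z=\begin{pmatrix}x&0\\xw&y\end{pmatrix},\qquad y^2=sp,\qquad b=x^2w_\nu-c .$$
Then
$$\alpha=(xe^1,\ xwe^1+ye^2),\quad \alpha_1'=x_\nu e^1+\frac b{2y}e^2,\quad \alpha_2'=w\alpha_1'+\frac{b+2c}{2x}e^1+y_\nu e^2. \tag{6.1}$$

**Proposition 6.2.** *The form $\varphi$ extends smoothly, as a G₂-structure, over the rods.*

*Proof.* By Lemma 6.1, the functions $x,w,p$ are smooth in $(s,\nu)$ up to the rod. There $p>0$, $(x,xw)=\theta$ and $b=0$. The forms
$$se^1,\quad me^2,\quad me^3,\quad de^1,\quad dt-J\theta'e^1$$
are smooth on the local model. By (6.1), so are $\alpha-\theta e^1$ and $\alpha'-\theta'e^1$. Hence $\vartheta$, $\sigma$ and $\varphi$ are smooth. The volume form of $\varphi$ does not vanish on the rod, so $\varphi$ remains positive. ∎

### 6.2. The corners

**Proposition 6.3.** *The form $\varphi$ extends over the corner orbits. After a $C^1$ change of charts, the extension is a smooth G₂-structure.*

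*Proof.* Place the corner at $\nu=0$. A lower triangular change of basis of determinant one preserves the shape of $Z$, and it arranges that
$$\theta=(1+h\nu+k|\nu|,\ c\nu),\qquad k>0.$$
Let $r=(\nu^2+s)^{1/2}$. We write $u=O(r^\kappa)$ if every $(r\partial_\nu)^i(r^2\partial_s)^ju$ is bounded by a multiple of $r^\kappa$, up to the rods.

If such a $u$ vanishes on the rods, then $u/s=O(r^{\kappa-2})$. If it satisfies a better pointwise bound, then interpolation improves all its derivatives, with an arbitrarily small loss in the exponent. The number $\delta\in(0,\frac1{10})$ below may decrease from line to line.

*Step 1: scale-invariant bounds.* On $\{r\approx r_0\}$, rescale $\nu$ by $r_0$ and $s$ by $r_0^2$, and conjugate $G$ by $\operatorname{diag}(r_0^{-1/2},r_0^{-1})$. By (5.1), the hypotheses of Lemma 6.1 hold uniformly in $r_0$. For boxes crossing $\nu=0$, we use one affine branch of $\theta$. It follows that
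$$x=1+O(r),\qquad w=c\nu+O(r^{3/2}),\qquad p=O(1),\quad p\gtrsim1,\qquad b=O(r^{1/2}).$$

With $a=4sx\sqrt p$, the three components of (E) are
$$2yy_{\nu\nu}+a\big((y^2)_{ss}+2x^2w_s^2\big)=-\frac{3b^2+4bc}{2x^2}, \tag{6.2}$$
$$x^2w_{\nu\nu}+4xx_\nu w_\nu+a\big(x^2w_{ss}+4xx_sw_s\big)=\frac{x_\nu(b+2c)}x+\frac{y_\nu b}y, \tag{6.3}$$
$$2xx_{\nu\nu}+a(x^2)_{ss}=\frac{b^2}{2y^2}. \tag{6.4}$$

*Step 2: improved expansions.* Divided by $s$, equation (6.2) reads
$$p_{\nu\nu}-\frac{p_\nu^2}{2p}+x\sqrt p\,\Delta_Xp=O(r^{-3/2}).$$
Lemma A.1 applies with the function $\sqrt p$. It gives $\sqrt p=P+O(r^\delta)$ for a constant $P>0$.

Put $n=m/\sqrt P$, and replace $r$ by the comparable function $(\nu^2+n^2)^{1/2}$. The operator
$$\mathcal D=\partial_\nu^2+4Ps\,\partial_s^2=\partial_\nu^2+\partial_n^2-n^{-1}\partial_n$$
satisfies $\mathcal Dr=0$ and $\mathcal Dr^2=2$. For $0<\kappa\le\frac35$ it also satisfies
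$$\mathcal D(nr^\kappa)\le-(1-\kappa-\kappa^2)r^{\kappa-1}.$$

Equation (6.3) gives $\mathcal Dw=O(r^{\delta-1/2})$, and $|w-c\nu|\lesssim r^2$ on the rods. On a small half-disc, compare $w-c\nu$ with $\pm(C_1nr^{1/2+\delta}+C_2r^2)$. We obtain
$$w=c\nu+O(r^{3/2+\delta}),\qquad b=O(r^{1/2+\delta}).$$
Now (6.4) gives $\mathcal Dx=O(r^{\delta-1})$. The barrier $Cnr^\delta$ yields
$$x=1+h\nu+kr+O(r^{1+\delta}).$$
In particular,
$$Q_{11}=\frac k{Pr}+O(r^{\delta-1}),\qquad Q_{12}=O(r^{\delta-1/2}),\qquad Q_{22}=P^2+O(r^\delta). \tag{6.5}$$

*Step 3: the three-form.* Use coordinates $z_i=|z_i|e^{i\phi_i}$ on the slice $\mathbb C^2$, with
$$2\nu=|z_1|^2-|z_2|^2,\qquad n=|z_1z_2|,\qquad 2r=|z|^2.$$
In a local trivialization over the corner orbit:

* the form $\vartheta^1_0=dt^1-ce^1$ is smooth;
* $e^2+ie^3=e^{i(\phi_1+\phi_2)}\tilde e$, where $\tilde e$ is smooth;
* up to smooth forms on the orbit, $e^1=d\phi_1+d\phi_2$;
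* up to bounded multiples of such forms, $\vartheta_0^2=dt^2+(h+k\nu/r)e^1$ equals $\frac kr(|z_1|^2d\phi_1-|z_2|^2d\phi_2)$.

Say that a form has order $\kappa$ if the $i$-th derivatives of its coefficients are bounded by multiples of $r^{\kappa-i/2}$. The forms $\vartheta_0^2$, $d\nu$, $me^2$, $ds\wedge e^1$ and $se^1$ have orders $-\frac12$, $\frac12$, $1$, $1$ and $\frac32$ respectively. Substituting Step 2 in (6.1) gives
$$\vartheta^1=\vartheta^1_0+O(r^\delta),\qquad\vartheta^2=\vartheta_0^2+O(r^{\delta-1/2}),$$
$$\sigma_1=e^{23}+\frac kr\,n\,dn\wedge e^1+O(r^\delta),\qquad\sigma_2=P\,d(me^2)+O(r^{\delta+1/2}).$$
We insert these and (6.5) in (3.1). If $\omega_0$ denotes the standard Kähler form of $\mathbb C^2$, the result is
$$\varphi=-\vartheta_0^1\wedge(e^{23}+2k\,\omega_0)-2kP^{3/2}\operatorname{Im}(dz_1\wedge dz_2\wedge\tilde e)+O(r^\delta).$$
The leading part is a smooth positive three-form. So $\varphi$ is a Hölder continuous G₂-structure across an orbit of codimension four, and Lemma A.2 applies. ∎

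### 6.3. Global geometry

**Theorem 6.4.** *The manifold $M=M(\theta,Q_\infty)$ is complete and simply connected. It has type $Q_\infty$ and holonomy G₂, and it has $b_2=N-1$ and $b_3=1$. Balls of large radius $T$ have volume $\approx T^{7-\operatorname{rank}Q_\infty}$.*

*Proof.* The type follows from (5.1). Outside a compact set, $\det Q\approx\rho^{-4/3}$, $\rho^{-1}$ or $1$, according to the rank. Correspondingly, let $\varrho=\rho^{1/3}$, $\rho^{1/2}$ or $(1+s+\nu^4)^{1/4}$. By Proposition 3.1, the proper function $\varrho$ has bounded gradient outside a compact set. So $M$ is complete.

Moving first in $s$ and then in $\nu$ shows that the distance from a corner orbit is $\lesssim\varrho$. Integrating $\det Q\,ds\,d\nu$ over $\{\varrho\le T\}$ gives the volume growth.

The fundamental group is $\Gamma$ modulo the classes of the $C_j$, so it is trivial. The manifold retracts onto the preimage of $[\nu_1,\nu_N]\subset\{s=0\}$. This consists of $N$ lens spaces joined by $N-1$ cylinders over orbits with the rational homology of $S^1\times S^3$. The $SU(2)$-orbit is homologically non-trivial in each piece. The Mayer–Vietoris sequence gives the Betti numbers.

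If the holonomy is not G₂, then $M$ has a parallel vector field [BS, Lemma 1]. So it has a maximal flat factor $\mathbb R^d$ with $d\in\{1,3,7\}$, and we may assume that $\mathcal G$ acts linearly on this factor. An invariant vector would translate a corner orbit into a continuum of corner orbits, which is impossible. Hence $d\ne1$. The fibre over $0\in\mathbb R^d$ is then an invariant coassociative submanifold or a point. In either case $c=0$, a contradiction. ∎

## 7. Classification

### 7.1. Uniqueness

By (5.1) and (6.5), our solution satisfies
$$Q\approx Q_\infty+\rho^{-\gamma}I+\sum_jr_j^{-1}L_j,\qquad\text{and }\ |Q-Q_\infty|\lesssim\rho^{-\gamma}\text{ outside a compact set}. \tag{7.1}$$

**Theorem 7.1.** *Let $\tilde G$ be a smooth solution of (E) on $\{s>0\}$ with boundary value $\theta\theta^T$. If $\tilde G_s$ satisfies (7.1), then $\tilde G=G$.*

*Proof.* Integrating (7.1) shows that $\tilde G\approx G_0$, so its coefficient $\tilde a$ is comparable to $a_0$. It also shows that
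$$G(s/\tau)\le\tilde G(s)\le G(\tau s)$$
for some $\tau\ge1$. Take the least such $\tau$, and suppose that $\tau>1$.

Choose $\eta\in(\tau^{3/4},\tau)$ close to $\tau$, and let $\epsilon_0>0$. We prove that
$$\tilde G(s)\le G(t)\ \text{ for }t=\eta s+\epsilon_0,\qquad\tilde G(s)\ge G(t)\ \text{ for }t=s/\eta-\epsilon_0\ge0. \tag{7.2}$$
Letting $\epsilon_0\to0$ then contradicts the choice of $\tau$.

Either inequality can fail only where $s/\tau<t<\tau s$. This region $\mathcal U$ is a half-plane at positive distance from $s=0$, and the inequality holds on its boundary. Write $G_t=G(t(s),\nu)$.

*Step 1: the coefficient.* Suppose that the upper inequality fails at a point. One eigenvalue of $G_t^{-1}\tilde G$ then exceeds $1$. By concavity of $G$, the other is at least $s/(\tau t)$. Hence
$$\tilde a\ge\tau^{-1/2}\frac st\,a(t)\ge\tau^{-3/2}a(t)\ge\eta^{-2}a(t).$$
Since $G_{ss}\le0$, the function $G_t$ is a supersolution for $\tilde a$ at that point.

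Similarly, where the lower inequality fails we have $\tilde a\le\tau^{3/2}a(t)\le\eta^2a(t)$. There $G_t$ is a subsolution for $\tilde a$.

In rank two, (7.1) shows that (7.2) holds outside a compact subset of $\overline{\mathcal U}$. Lemma 4.1(ii) then proves it everywhere. From now on the rank is at most one.

*Step 2: a barrier at infinity.* For a large $\Lambda_2$, put
$$\underline G_t=\theta\theta^T+tQ_\infty+\underline K(t/\Lambda_2),\qquad\Psi=G_t-\underline G_t .$$
By Lemma 4.4 and (5.1), on $\mathcal U$ we have
$$\mathcal E^\beta_{\tilde a}(\underline G_t)\gtrsim f(\rho^{-2}+|\beta|^2),\qquad\Psi\approx fI,\qquad|\Psi_s|\lesssim f/s. \tag{7.3}$$

We also have $|\Psi_\nu|\lesssim f/\rho$. Indeed, where $s\gtrsim|\nu|^\lambda$, the function $G-sQ_\infty$ is convex in $\nu$ and of size $\rho^2\approx f$. Elsewhere, for large $|\nu|$, use $\mathcal E_0^\beta(G)\ge0$ with $\beta$ as in (4.3). This gives
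$$K_{\nu\nu}\ge-C(|K_\nu|/\rho+f/\rho^2)I,$$
and we absorb as in Lemma 6.1.

Let $g=\rho^\delta$. These bounds give
$$|\mathcal L^\beta_{\tilde a}(g\Psi)-g\,\mathcal L^\beta_{\tilde a}\Psi|\le C\delta\,gf(\rho^{-2}+|\beta|/\rho)\le\tfrac12g\,\mathcal E^\beta_{\tilde a}(\underline G_t) \tag{7.4}$$
for all $\beta$, once $\delta$ is small.

*Step 3: conclusion.* Suppose that the upper inequality fails. We have $G_t-\tilde G\ge-CfI$ on $\mathcal U$, and $g\to\infty$. So for some $\epsilon>0$, the function $G_t+\epsilon g\Psi$ touches $\tilde G$ from above at a point of failure. Take the minimizing $\beta$ for $G_t$. By Step 1 and (7.4),
$$\mathcal E_{\tilde a}^\beta(G_t+\epsilon g\Psi)\le(1+\epsilon g)\,\mathcal E_{\tilde a}^\beta(G_t)-\tfrac12\epsilon g\,\mathcal E_{\tilde a}^\beta(\underline G_t)<0 .$$
This contradicts Lemma 4.1(i).

For the lower inequality, we first note that $\tilde G\ge\underline G_t$. To see this, take a convex combination of the bounds
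$$\tilde G-\theta\theta^T\ge\tfrac s\tau Q_\infty+C^{-1}fI\qquad\text{and}\qquad\tilde G-\theta\theta^T\ge sQ_\infty-CfI .$$
The weight needed on the second is small when $\eta$ is close to $\tau$. So the claim holds for large $\Lambda_2$.

If the lower inequality fails, then some $G_t-\epsilon g\Psi$ touches $\tilde G$ from below at a point of failure, and $\epsilon g\le1$ there. For every $\beta$,
$$\mathcal E_{\tilde a}^\beta(G_t-\epsilon g\Psi)\ge(1-\epsilon g)\,\mathcal E_{\tilde a}^\beta(G_t)+\tfrac12\epsilon g\,\mathcal E_{\tilde a}^\beta(\underline G_t)>0 .$$
This again contradicts Lemma 4.1(i). ∎

### 7.2. From manifolds to solutions

**Proposition 7.2.** *Let $M$ be as in §2.2, complete and of type $Q_\infty$. Then its principal part has the form (3.1) over the whole half-plane $\{s>0\}$. The matrix $G$ solves (E), with boundary value $\theta\theta^T$ for an integral ladder $\theta$ whose lattice is $\Gamma$. Moreover, (7.1) holds.*

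*Proof.* *The quotient.* Killing fields on a compact Ricci-flat manifold are parallel. So $M$ is non-compact and, by the splitting theorem [CG], it has one end. The simply connected surface $M/\mathcal G$ therefore has at most one boundary line.

The rod circles generate $\pi_1(\mathcal G)$, which has rank two. So this line exists and contains a corner. It follows that $m=0$ along it. By properness, $(m,\nu)$ maps the interior diffeomorphically onto $\{m>0\}$. There are finitely many corners, since $Q$ is unbounded at each of them.

*The principal part.* Choose a section over $\{\nu=0\}$ along which $\mu$ points in the third direction. Extend it by the flow of $\nabla\nu/|\nabla\nu|^2$. Apply (2.1) to the associative plane spanned by $U_1,U_2,\nabla\nu$.

This gives the shape (3.1), where $\vartheta,\sigma,\sigma_0$ have no $d\nu$-components and $d'\sigma=d\sigma_0=0$. An invariant closed two-form on $(0,\infty)\times SU(2)$ equals $d(\sum f_i(m)e^i)$, where $(f_i)$ is its moment map. So, with the frame suitably oriented,
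$$\sigma_0=d(me^3),\qquad\sigma=d'(Ze+ze^3).$$
The relation $\sigma_l\wedge\sigma_0=0$ reads $(mz)_m=0$. As $z$ is a component of $(\zeta^1,\zeta^2)$, it is bounded near $m=0$, and so $z=0$. The orientation of the triple gives $\det Z>0$.

The first equation of (3.2) gives $\vartheta=dt-JZ_\nu e+b_0\,dm$ for some $\mathbb R^2$-valued function $b_0$. The third gives $\partial_\nu b_0=0$, so we can absorb $b_0$ into $t$, and it also gives (3.3). By the second equation and (3.3), the skew part of $Z_\nu Z^T$ is constant. Evaluating $\varphi$ on an $SU(2)$-orbit identifies it as $-\frac c2J$. Hence (E) holds.

*The boundary.* On a rod, let $(u,E_1)$ generate the stabilizer. By equivariance, both $\zeta^l$ are parallel to the first axis, so $G=\theta\theta^T$. The definitions of the multi-moment maps give $J\theta'=u$ and $u\cdot\theta=c$. Thus $\theta$ is piecewise affine with $\theta\wedge\theta'=c$. In particular, each jump of $\theta'$ equals $q_j\ell_j$ for some $q_j\ne0$.

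At a corner, one circle of $T^2$ acts on the slice $\mathbb C^2$ with weights $(1,-1)$. To leading order, $(\nu-\nu_j,\mu)$ is its hyperkähler moment map, up to positive scalings of the components. So $\nu-\nu_j$ is proportional to $|z_1|^2-|z_2|^2$ at leading order, and $r_j\approx|z|^2$. This gives $Q\approx I+r_j^{-1}L_j$ near the corner, and hence (7.1).

The invariant function $G(\ell_j,\ell_j)$ has an expansion $A_0+A_1|z_1|^2+A_2|z_2|^2+O(|z|^4)$. Since $G_s>0$, we have $A_1+A_2\ge0$. So its kink along the boundary is convex, and $q_j>0$.

A rod circle fixes an associative plane. It therefore rotates the normal plane and the span of $V_2,V_3$ with the same absolute weight. Faithfulness then shows that its period is $2\pi$. Faithfulness at a corner gives primitivity. Finally, these circles generate $\Gamma$, because $M$ is simply connected. ∎

**Theorem 7.3.** *In the setting of Proposition 7.2, suppose that $Q_\infty$ is admissible. Then $M$ is equivariantly isomorphic to $M(\theta,Q_\infty)$.*

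*Proof.* By Proposition 7.2 and Theorem 7.1, the principal parts are isomorphic. Each manifold is the metric completion of its principal part. ∎

We call $M$ *equivariantly asymptotically conical* if its end is equivariantly diffeomorphic to the end of a G₂ cone, on which $\mathcal G$ commutes with dilations, and the difference of the three-forms tends to zero.

**Corollary 7.4.** *Every complete simply connected equivariantly asymptotically conical G₂ manifold with this symmetry and $c>0$ is isomorphic to $M(\theta,0)$ for some integral ladder $\theta$.*

*Proof.* Let $\varrho$ be the radius of the cone. Corner orbits of $M$ are isolated, so the cone has none. Hence $U_1,U_2$ are independent on the cone, and $Q\approx\varrho^{-2}I$.

On the cone, $\nu$ and $\mu$ are homogeneous of degrees $3$ and $4$. They have no common zero. Indeed, $\mu\ne0$ on the principal part, and along a rod the radial field is parallel to $\nabla\nu\neq0$. Thus $\rho\approx\varrho^3$ on $M$, and $M$ has type $0$. ∎

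## 8. Examples

**Ladders with any number of corners.** Let $v_0,\dots,v_N\in\mathbb Z^2$ have primitive differences $n_j=v_j-v_{j-1}$, with
$$n_j\wedge v_j>0,\qquad n_j\wedge n_{j+1}>0 .$$
Put $\ell_j=c\,n_j/(n_j\wedge v_j)$. Then $\ell_{j+1}-\ell_j$ is a positive multiple of $v_j$, so these points are the corners of an integral ladder. For instance, we can take
$$v_j=\big(j,\ h+\tfrac12j(j+1)\big),\qquad h\in\mathbb Z,\quad h>\tfrac12N(N-1).$$
Hence every value of $b_2$ occurs with each of the growth rates $7$, $6$ and $5$.

**The manifold $S^3\times\mathbb R^4$.** For $N=1$, the manifold is a rank four vector bundle over a simply connected lens space, so it is $S^3\times\mathbb R^4$. By Corollary 7.4, the case $Q_\infty=0$ is the Bryant–Salamon metric.

After normalizing $c$, we obtain a complete metric for every point of the three-dimensional cone $\{Q_\infty\ge0\}$, apart from two rays. The Bryant–Salamon metric lies at the vertex, metrics of sextic growth lie on the boundary, and metrics of quintic growth lie in the interior. We expect, but have not checked, that the collapsed metrics on this manifold in [Fo] lie on the boundary.

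**Associative submanifolds.** The image of $(m,\nu)$ is convex. So [AT, Corollary 6.11] shows that every $M(\theta,Q_\infty)$ has a $T^2$-invariant associative fibration. In the first gauge used in the proof of Proposition 3.1, its regular fibres are the cylinders $T^2\times\mathbb R_\nu$. The $N$ corner orbits are associative lens spaces.

## Appendix A. Removable singularities

**Lemma A.1.** *On a ball in $\mathbb R_\nu\times\mathbb R^4_X$, let $\mathcal P=\partial_\nu^2+A\,\Delta_X$ with $A\approx1$. Let $u$ be bounded, and smooth off $\{X=0\}$. Let $h$ be an increasing bi-Lipschitz smooth function on the range of $u$. If*
$$\mathcal Pu\ge-C|X|^{-3/2},\qquad\mathcal P\,h(u)\le C|X|^{-3/2},$$
*then $u$ is uniformly Hölder continuous on smaller balls. Moreover, a bounded solution of $\mathcal Pu=0$ off $\{X=0\}$ is determined by its boundary values.*

*Proof.* We have $\mathcal P|X|^{-2}=0$ and $\mathcal P|X|^{1/2}\gtrsim|X|^{-3/2}$. The first identity gives the last assertion.

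By the second, $-u-C'|X|^{1/2}$ and $h(u)-C'|X|^{1/2}$ are supersolutions off $X=0$. Add $\epsilon|X|^{-2}$ and truncate from above. This produces viscosity supersolutions of Pucci's equation on the whole ball. Apply the weak Harnack inequality [CC, Theorem 4.8], and let $\epsilon\to0$.

On at least half of any ball, $u$ lies on one side of the midpoint of its range. Using the corresponding supersolution, we obtain
$$\operatorname{osc}_{B_{r/2}}u\le\kappa\operatorname{osc}_{B_r}u+Cr^{1/2}$$
for some $\kappa<1$. Iteration gives the result. ∎

**Lemma A.2.** *Let $\varphi$ be a Hölder continuous G₂-structure which is smooth and torsion-free off a submanifold $\Sigma$ of codimension four. Then $\varphi$ is smooth in harmonic coordinates.*

*Proof.* A Hölder continuous metric has $C^{1,\delta}$ harmonic coordinates $u^i$ [Ta, §3.9]. Off $\Sigma$ the metric is Ricci-flat, so Bochner's formula gives
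$$\Delta g^{ij}=2\langle\nabla^2u^i,\nabla^2u^j\rangle,\qquad g^{ij}=\langle\nabla u^i,\nabla u^j\rangle .$$
The functions $g^{ij}$ are bounded and $\Sigma$ has zero capacity. A cut-off argument with $i=j$ shows that $\nabla^2u^i\in L^2_{\rm loc}$, and that the system holds weakly across $\Sigma$.

In the coordinates $u^i$, this is a diagonal elliptic system with quadratic growth in the gradient. Its continuous weak solutions are smooth [Gi, Chapter VI]. Finally, $\varphi$ is continuous and is parallel off $\Sigma$, so it is smooth. ∎
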